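\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{qus}[dfs]{Question}
\newtheorem{cors}[dfs]{Corollary}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathrm{C}}

\begin{document}

\title[Stability over infinite-dimensional compacta]{Stability in the Cuntz semigroup over infinite-dimensional compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact metrisable space, and let $a,b\in\C(X,\K)$ be positive. For finite-dimensional $X$, the sharp form of Toms's stability theorem gives $a\precsim b$ once the rank of $b$ exceeds that of $a$ by $(\dim X-1)/2$. We prove this with the local dimension in place of $\dim X$, for every $X$ with Haver's property C, finite-dimensional or not. We characterise the spaces over which the theorem holds, and show that they lie strictly between the C-spaces and the weakly infinite-dimensional spaces.

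We obtain the following consequences:
\begin{enumerate}
\item[(i)] the Dixmier--Douady triviality theorem holds over exactly these spaces;
\item[(ii)] $\C(X)$ has the corona factorisation property if and only if $X$ is weakly infinite-dimensional;
\item[(iii)] corona factorisation does not imply $\omega$-comparison, even for commutative $C^*$-algebras;
\item[(iv)] a weakly infinite-dimensional compactum need not be a C-space.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

In 1963, Dixmier and Douady proved that a separable continuous field of infinite-dimensional Hilbert spaces over a finite-dimensional compact space is trivial, and that this can fail over an infinite-dimensional one (\cite{DD}). Theirs is one of several stability theorems in which an excess of fibre dimension overcomes the topology of the base. The version for Cuntz subequivalence is due to Toms: if $X$ is a \emph{compactum} (a compact metrisable space) of dimension $d$, and $a,b$ are positive matrices over $\C(X)$ with $\rank a+9d\le\rank b$ everywhere, then $a\precsim b$ (\cite[Theorem 3.15]{To1}). This was later sharpened, and extended to infinite rank.

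\begin{thms}[Toms \cite{To2}, Robert--Tikuisis \cite{RT}]\label{known}
Let $X$ be a finite-dimensional compactum, and let $a,b\in\C(X,\K)_+$ satisfy $\rank a(x)+(\dim X-1)/2\le\rank b(x)$ for all $x$. Then $a\precsim b$, and the Hilbert module of $a$ embeds in that of $b$.
\end{thms}

The constant cannot be lowered in general, and for each individual $X$ it is correct up to a bounded error (\cite{EN}, \cite{Ph}). We are concerned with the remaining hypothesis, that $X$ be finite-dimensional. Let $\dim_xX\in\{0,1,\dots,\infty\}$ be the least dimension of a closed neighbourhood of $x$. Say that $X$ has \emph{rank stability} if $a\precsim b$ whenever $a,b\in\C(X,\K)_+$ satisfy
\begin{equation}\label{gap}
\rank a(x)+\frac{\dim_xX-1}{2}\le\rank b(x),\quad\forall x\in X.
\end{equation}
Here $\infty\le\infty$ is allowed.

\begin{qus}\label{mainq}
Which compacta have rank stability?
\end{qus}

Dimension theory offers two candidates, both recalled in Section \ref{prelim}. The larger is Alexandroff's class of weakly infinite-dimensional spaces, which are those with no infinite essential family of pairs of closed sets. The smaller is the class of C-spaces of Haver and Addis--Gresham (\cite{Ha}, \cite{AG}). Our main result (Theorem \ref{main}) is that, for compacta,
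\[
\text{property C}\ \Longrightarrow\ \text{rank stability}\ \Longrightarrow\ \text{weak infinite-dimensionality},
\]
and that \emph{neither implication can be reversed}. An exact criterion is the following: for every sequence of nowhere vanishing positive elements, some finite direct sum of them dominates the trivial line bundle. When it holds, (\ref{gap}) gives an embedding of Hilbert modules. Thus Theorem \ref{known} extends to every C-space, yet it can fail at the first infinite value of Borst's transfinite covering dimension (\cite{Bo}).

Section \ref{apps} contains the applications listed in the abstract. Whether every weakly infinite-dimensional compactum is a C-space is an old question, which goes back to the introduction of property C (see \cite{AG}, \cite{Fe}). A counterexample was announced in a 2005 preprint of Borst. We know of no published version, and we make no use of it. As for (iii), $\omega$-comparison implies corona factorisation (\cite{OPR}), and Bosa and Petzka separated the two for abstract semigroups (\cite{BP}). We know of no earlier $C^*$-algebra which separates them.

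Several ideas below have precedents. The use of property C to produce nowhere vanishing sections is close to the selection theorems of Uspenskij and Gutev--Valov (\cite{Us}, \cite{GV}). Detecting essential maps by the orthogonal complement of a vector-valued function is an idea of Phillips (\cite{Ph}). Sums of line bundles with nonzero Euler class appear in \cite{DD} and \cite{Vi}. Our examples are inverse limits which preserve a homotopical obstruction, as in the work of Dranishnikov and Dydak--Walsh (\cite{Dr}, \cite{DW}); the latter brought the Sullivan conjecture into dimension theory. Treating different maps on different level sets of one function recalls \cite{RSW}. The new ingredient is a way to reorder such an inverse system so that the damage done to the obstruction does not accumulate.

Section \ref{prelim} fixes notation, Section \ref{stab} answers Question \ref{mainq}, and Section \ref{apps} draws the consequences.

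\section{Preliminaries}\label{prelim}

Let $X$ be a compactum, let $\K$ be the compact operators on $\ell^2$, and put $A=\C(X,\K)$. For $a,b\in A_+$, we write $a\precsim b$ if $a$ is a limit of elements $vbv^*$ with $v\in A$. The resulting ordered semigroup of equivalence classes is $\mathrm{Cu}(\C(X))$.

A \emph{section} of $b$ is a continuous map $\xi:X\to\ell^2$ with $\xi(x)\in\overline{b(x)\ell^2}$ for all $x$. The sections form the Hilbert module $H_b=\overline{b\,\C(X,\ell^2)}$, and every countably generated Hilbert $\C(X)$-module is of this form (see \cite[Section 2]{RT}). If $a=v^*v$ and $vv^*\in\overline{bAb}$, then $H_a$ embeds in $H_b$ and $a\precsim b$. Let $\theta_1$ be a constant rank one projection. Then $\theta_1\precsim b$ if and only if $b$ has a nowhere vanishing section. In infinite direct sums we rescale the summands so that their norms tend to zero.

By a \emph{pair} in $X$ we mean two disjoint closed sets $(F^+,F^-)$. A \emph{partition} for it is a closed set $L$ whose complement is the union of disjoint open sets $U\supseteq F^+$ and $V\supseteq F^-$. The space $X$ is \emph{weakly infinite-dimensional} if every sequence of pairs has partitions with empty intersection. It is a \emph{C-space} if, for every sequence of open covers $\mathcal U_n$, there are families $\mathcal V_n$ of pairwise disjoint open sets such that $\mathcal V_n$ refines $\mathcal U_n$ and $\bigcup_n\mathcal V_n$ covers $X$. Every compactum which is a countable union of finite-dimensional subspaces is a C-space, and there are others (\cite[Chapter 6]{E}).

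For $U\subseteq X$ open, $\rho_U:X\to[0,1]$ denotes a continuous function which is nonzero exactly on $U$. Cohomology is \v Cech cohomology with coefficients in $\mathbb F_2$, and $|y|$ is the degree of a class $y$. We use the standard properties of the Steenrod squares (\cite{SE}), which pass to compacta by continuity.

\section{A stability theorem for $\mathrm{Cu}(\C(X))$}\label{stab}

\subsection{Strategy}

We first isolate a condition, the section property, which follows from property C. A general position argument shows that it implies rank stability (Theorem \ref{generic}). Its restriction to matrices of bounded size turns out to be equivalent to weak infinite-dimensionality (Proposition \ref{bounded}). We then prove a reordering result for towers of compacta (Proposition \ref{reorder}), and use it to build the two examples (Theorems \ref{ex1} and \ref{ex2}). The first example needs only Steenrod squares. The second uses the Sullivan conjecture, and nothing else in the paper depends on it.

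\subsection{The section property}

\begin{dfs}
A compactum $X$ has the \emph{section property} if, for every sequence $b_1,b_2,\dots$ of nowhere vanishing elements of $\C(X,\K)_+$, there are sections $\xi_n$ of $b_n$ with no common zero.
\end{dfs}

By compactness, the conclusion says that $\theta_1\precsim b_1\oplus\dots\oplus b_N$ for some $N$.

\begin{lms}\label{section}
Let $X$ be a compactum.
\begin{enumerate}
\item[(i)] If $X$ is a C-space, then it has the section property.
\item[(ii)] The section property passes to closed subsets.
\item[(iii)] If $X$ has the section property and $c\in\C(X,\K)_+$ has infinite rank everywhere, then $c$ has a pointwise orthonormal infinite sequence of sections.
\end{enumerate}
\end{lms}

\begin{proof}
(i) Let $\mathcal U_n$ consist of the open sets on which some section of $b_n$ does not vanish. Take the families $\mathcal V_n$ given by property C, and retain finitely many of their members which cover $X$. For each retained $V\in\mathcal V_n$, choose a section $\xi_{n,V}$ of $b_n$ which does not vanish on $V$. Put $\xi_n=\sum_V\rho_V\xi_{n,V}$.

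(ii) Given a closed set $Y$, extend each $b_n$ to a positive element over $X$ and add $\rho_{X\setminus Y}\theta_1$.

(iii) Fix $\delta>0$. The sets of $x$ such that $c(x)$ has an eigenvalue in $(\delta',\delta)$ are open, and they increase to $X$ as $\delta'\downarrow0$. So there are $\delta_1>\delta_2>\dots>0$ such that each $c(x)$ has an eigenvalue in each $(\delta_{n+1},\delta_n)$. Let $g_n\ge0$ be continuous and nonzero exactly on this interval. The elements $g_n(c)$ are mutually orthogonal and nowhere zero. Split them into infinitely many infinite families. For each family, add up finitely many sections with no common zero, and normalise.
\end{proof}

\subsection{General position}

Fix $a,b\in A_+$, and let $\mathcal E=\overline{bAa}$. For $\epsilon>0$ and a closed set $Y\subseteq X$, put
\[
\Omega(Y,\epsilon)=\{w\in\mathcal E\mid w(x)^*w(x)+(\epsilon-a(x))_+\text{ is invertible for all }x\in Y\}.
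\]
This is an open subset of $\mathcal E$. The operator in question is $\epsilon$ plus a compact operator. It is therefore invertible exactly when $w(x)$ is injective on the spectral subspace of $a(x)$ for $[\epsilon,\infty)$.

\begin{lms}\label{dense}
Suppose that $\rank a+(\dim Y-1)/2\le\rank b$ on $Y$, and that $Y$ is finite-dimensional or has the section property. Then $\Omega(Y,\epsilon)$ is dense in $\mathcal E$.
\end{lms}

\begin{proof}
Restriction to a closed set maps $\mathcal E$ onto the corresponding space over that set, and so is an open map. To prove density for a closed set, we may therefore work over that set alone.

Suppose first that $d=\dim Y<\infty$, and let $x_0\in Y$. Choose $\epsilon'\in(0,\epsilon)$ and $\delta>0$ outside the spectra of $a(x_0)$ and $b(x_0)$, respectively. On a small closed neighbourhood $V$ of $x_0$ in $Y$, the spectral projections
\[
p=\chi_{(\epsilon',\infty)}(a),\qquad q=\chi_{(\delta,\infty)}(b)
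\]
are continuous and trivial, of finite ranks $i$ and $j$. For $\delta$ small we have $j\ge i+(d-1)/2$. Given $w$, regard $qwp$ as a map from $V$ to the $j\times i$ matrices. The non-injective matrices form a finite union of submanifolds of real codimension at least $2(j-i+1)>d$. Approximate $qwp$ by a map which factors through a piecewise linear map on a finite complex of dimension at most $d$. Almost every translate of this map takes only injective values. Hence a small perturbation of $w$ by an element of $q\C(V,\K)p$ is injective on the range of $p$. So $\Omega(V,\epsilon)$ is dense, and $\Omega(Y,\epsilon)$ is a finite intersection of such dense open sets.

Now suppose that $\dim Y=\infty$, so that $b$ has infinite rank on $Y$. We may take $Y=X$. It suffices to approximate elements $w\in g(b)\mathcal E$, where $g$ vanishes on some $[0,\delta]$. Let $c=h(b)$, where $h\ge0$ is nonzero exactly on $(0,\delta)$. Then $c$ has infinite rank everywhere. Lemma \ref{section} (iii) gives a strongly continuous family $s(x)$ of isometries of $\ell^2$ with ranges in $\overline{c(x)\ell^2}$. We have $sa\in\mathcal E$ and $w^*s=0$, whence
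\[
(w+\mu sa)^*(w+\mu sa)=w^*w+\mu^2a^2 .
\]
Thus $w+\mu sa\in\Omega(Y,\epsilon)$ for every $\mu>0$.
\end{proof}

\begin{thms}\label{generic}
Let $X$ be any compactum, and let $a,b\in A_+$. Suppose that $\{x\mid a(x)\ne0\}$ is covered by countably many closed sets $Y$ which satisfy the hypotheses of Lemma \ref{dense}. Then the elements $w\in\overline{bAa}$ with $\overline{Aw}=\overline{Aa}$ form a dense $G_\delta$. In particular, there is $v\in A$ with $v^*v=a$ and $vv^*\in\overline{bAb}$.
\end{thms}

\begin{proof}
The condition defining $\Omega$ is automatic where $a$ vanishes. So $\Omega(X,\epsilon)$ is dense for every $\epsilon>0$, by Baire's theorem.

We claim that the open set $O_\gamma=\{w\in\mathcal E\mid\operatorname{dist}(a,Aw)<\gamma\}$ is dense for each $\gamma>0$. Let $w_0\in\mathcal E$ and $\epsilon<\gamma/2$. Let $f$ be continuous with $0\le f\le1$, equal to $0$ on $[0,\epsilon]$ and to $1$ on $[2\epsilon,\infty)$. Take $w_1\in\Omega(X,\epsilon)$ close to $w_0$, and put $w=w_1f(a)$. This is close to $w_0$ if $\epsilon$ is small. For some $\delta>0$ we have $w_1^*w_1+(\epsilon-a)_+\ge\delta$, and so $w^*w\ge\delta f(a)^2$. Hence $f(a)\in\overline{Aw}$, and $\operatorname{dist}(a,Aw)\le\|a-af(a)\|<\gamma$. This proves the claim.

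The set in the statement is $\bigcap_mO_{1/m}$, so it is a dense $G_\delta$. Let $w$ belong to it, with polar decomposition $w=u|w|$ in $A^{**}$. Since $a^{1/2}\in\overline{|w|A}$, the element $v=ua^{1/2}$ lies in $\overline{wA}\subseteq\overline{bA}$, and $v^*v=a$.
\end{proof}

\subsection{Bounded matrix size}

\begin{props}\label{bounded}
The following are equivalent for a compactum $X$:
\begin{enumerate}
\item[(i)] $X$ is weakly infinite-dimensional;
\item[(ii)] for every $m$, and every sequence $b_n\in A_+$ with $\theta_1\precsim b_n^{\oplus m}$ for all $n$, there are sections of the $b_n$ with no common zero;
\item[(iii)] the same conclusion holds for every sequence of nowhere vanishing elements $b_n\in\mathrm M_2(\C(X))_+$.
\end{enumerate}
\end{props}

\begin{proof}
(i)$\Rightarrow$(ii). We use induction on $m$, the case $m=1$ being trivial. Each $b_n$ has sections $\xi_{n,1},\dots,\xi_{n,m}$ with no common zero. Consider the pair formed by the zero set of $\xi_{n,1}$ and the common zero set of $\xi_{n,2},\dots,\xi_{n,m}$. Apply (i) and compactness to successive tails of this sequence of pairs. We obtain partitions $L_n$, and a division of $\mathbb N$ into finite blocks $I$, such that $\bigcap_{n\in I}L_n=\emptyset$ for each block. Write $X\setminus L_n=U_n\sqcup V_n$, where $U_n$ contains the zero set of $\xi_{n,1}$. The $m-1$ sections
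\[
\rho_{V_n}\xi_{n,1}+\rho_{U_n}\xi_{n,r},\quad 2\le r\le m,
\]
have no common zero outside $L_n$. So each $\bigoplus_{n\in I}b_n$ has $m-1$ sections with no common zero, and the inductive hypothesis applies to these sums.

(ii)$\Rightarrow$(iii). The two columns of $b_n$ are sections with no common zero.

(iii)$\Rightarrow$(i). Group a given sequence of pairs in fours. For the $n$th group choose $f_n:X\to\mathbb R^4=\mathbb C^2$ whose $r$th real coordinate is $\pm1$ on the two sets of the $r$th pair. Put
\[
b_n=1-\frac{f_nf_n^*}{\max\{\|f_n(\cdot)\|^2,1/4\}} .
\]
This is positive and nowhere zero, and its range is orthogonal to $f_n(x)$ when $\|f_n(x)\|\ge1/2$. Take sections $\xi_n$ with no common zero, scaled to have norm less than $1$. Let $\phi$ be continuous, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$, and put
\[
g_n(x)=\phi(\|f_n(x)\|)f_n(x)+\xi_n(x).
\]
The two summands are orthogonal, so the $g_n$ have no common zero. The zero sets of their real coordinates are partitions for the given pairs.
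\end{proof}

\subsection{Reordering a tower}\label{towers}

Say that a continuous surjection $Y'\to Y$ of compacta is \emph{supported on} a locally closed set $G\subseteq Y$ if it is one-to-one over $Y\setminus G$. Call it a \emph{$k$-layer} if, moreover, its restriction over $G$ is the unit sphere bundle of an oriented Euclidean vector bundle of rank $k$. The layer is \emph{trivial} if this restriction is $G\times S^{k-1}\to G$. We allow $G=\emptyset$.

Consider a tower $X_J\to\dots\to X_0$ of surjections of compacta. Suppose that the $j$th step $X_{j+1}\to X_j$ is supported on a closed set $Z_j$, and has been given a \emph{type} $i(j)\in\{1,\dots,m\}$. Let $\widetilde Z_j$ be the preimage of $Z_j$ in $X_J$. Give an integer $0<k<2^m$ the \emph{label} $i$ if it is an odd multiple of $2^{m-i}$. The label $i$ then occurs $2^{i-1}$ times, a number which depends on neither $J$ nor $m$.

\begin{props}\label{reorder}
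Suppose that $\widetilde Z_j\cap\widetilde Z_{j'}=\emptyset$ whenever $j\ne j'$ have the same type. Then $X_J\to X_0$ has a factorisation
\[
X_J=Y_{2^m}\to Y_{2^m-1}\to\dots\to Y_1=X_0
\]
with the following property. If $k$ has label $i$, then $Y_{k+1}\to Y_k$ is supported on a topological disjoint union of sets $G_j$, indexed by the steps of type $i$. Over $G_j$ it is isomorphic to the restriction of $X_{j+1}\to X_j$ over a locally closed subset of $Z_j$.
\end{props}

\begin{proof}
Write $x_j$ for the image of $x\in X_J$ in $X_j$. For $x\in\widetilde Z_j$, put
\[
\ell_j(x)=\sum\big\{2^{m-i(r)}\ \big|\ r\le j,\ i(r)\le i(j),\ x\in\widetilde Z_r\big\},
\]
the sum being over $r$. The types which occur in it are distinct. We have:
\begin{enumerate}
\item[(a)] $0<\ell_j(x)<2^m$, and $\ell_j(x)$ has label $i(j)$;
\item[(b)] $\ell_j(x)$ depends only on $x_j$, and $\{x\in\widetilde Z_j\mid\ell_j(x)\ge k\}$ is closed;
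\item[(c)] if $j<j'$ and $x\in\widetilde Z_j\cap\widetilde Z_{j'}$, then $\ell_j(x)<\ell_{j'}(x)$.
\end{enumerate}
Only (c) needs comment. If $i(j')>i(j)$, every term of $\ell_j(x)$ occurs in $\ell_{j'}(x)$, which has a further term. If $i(j')<i(j)$, the terms which are lost are distinct powers of two smaller than $2^{m-i(j')}$, and the term $2^{m-i(j')}$ is gained.

For $1\le k\le2^m$, let $\tau_k(x)$ be the least $j$ with $x\in\widetilde Z_j$ and $\ell_j(x)\ge k$, or $J$ if there is none. Let the \emph{$k$-class} of $x$ be the fibre of $X_J\to X_{\tau_k(x)}$ through $x$. By (b), $\tau_k$ is constant on this fibre, so the $k$-classes define an equivalence relation. The relation is the union of the diagonal with the finitely many closed sets
\[
\{(x,x')\mid x\in\widetilde Z_j,\ \ell_j(x)\ge k,\ x_j=x'_j\}.
\]
Hence the quotient $Y_k$ is a compactum. Since $\tau_k\le\tau_{k+1}$, we have maps $Y_{k+1}\to Y_k$. By (a), $Y_{2^m}=X_J$. The steps before $\tau_1(x)$ are one-to-one over the images of $x$, so $Y_1=X_0$.

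Let $k$ have label $i$. For $j$ of type $i$, put $\widetilde G_j=\{x\in\widetilde Z_j\mid\ell_j(x)=k\}$, and let $\widetilde G$ be the union of these sets. The $\widetilde Z_j$ of type $i$ are disjoint and closed. So (b) shows that $\widetilde G$ is locally closed, and that each $\widetilde G_j$ is closed in it. Outside $\widetilde G$ we have $\tau_k=\tau_{k+1}$, by (a).

Let $x\in\widetilde G_j$. By (c), $\tau_k(x)=j$, and $\tau_{k+1}(x)$ is the next index $j'$ with $x\in\widetilde Z_{j'}$, or $J$. Thus the $k$-class of $x$ is the fibre over $x_j$, and its $(k+1)$-class is the fibre over $x_{j+1}$. In particular, $\widetilde G_j$ is a union of $k$-classes.

A continuous surjection of compacta carries a saturated locally closed set to a locally closed set, and restricts to a quotient map on it. Therefore the image of $\widetilde G$ in $Y_k$ is locally closed, and is the topological disjoint union of the images $G_j$ of the $\widetilde G_j$. For the same reason, the images of $\widetilde G_j$ in $Y_k$ and $Y_{k+1}$ are identified with its images in $X_j$ and $X_{j+1}$, respectively.
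\end{proof}

Both of our examples are inverse limits $X=\varprojlim X_j$ of surjections, built according to the following scheme. We regard a function on $X_j$ as a function on all later stages and on $X$. Once $X_j$ is constructed, we fix a countable dense set $\mathcal F_j\subseteq\C(X_j,\mathbb R)$. We give each $t\in\mathcal F_j$ a type $i(t)\in\mathbb N$ which is used for no other function, reserving an infinite set of types for each $j$. The union $\mathcal F$ of the $\mathcal F_j$ is dense in $\C(X,\mathbb R)$.

There will be countably many \emph{tasks}. Each consists of a distinguished function $t\in\mathcal F$ and some further data defined at a finite stage. By a diagonal enumeration, we attend to one available task at each stage, and to every task eventually. If the task at stage $j$ has distinguished function $t$, then $X_{j+1}\to X_j$ is given the type $i(t)$, and will be supported on a closed subset of the level set
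\[
\{t=c_j\},\quad\text{where }c_j=1/(j+2).
\]
The $c_j$ are distinct, so Proposition \ref{reorder} applies to each $X_J\to X_0$, for all large $m$.

\subsection{A weakly infinite-dimensional space without the section property}

\begin{lms}\label{steenrod}
Let $q$ be a power of two, and let $\pi:Y'\to Y$ be a trivial $q$-layer. Let $z,u\in H^*(Y)$ be homogeneous, with $|z|<q$. If $zu^{2q}\ne0$, then $\pi^*(zu^q)\ne0$.
\end{lms}

\begin{proof}
Let $M$ be the mapping cylinder of $\pi$, and let $N=M\setminus Y'$, so that $H^*(M,Y')=H_c^*(N)$. Let $G$ be the set on which the layer is supported. The part of $N$ over $G$ is $G\times\mathbb R^q$. The parts over $Y\setminus\overline G$ and over $\overline G\setminus G$ are products with $[0,1)$, and so have no compactly supported cohomology. Hence
\[
H_c^*(N)\cong H_c^*(N|_{\overline G})\cong H_c^*(G\times\mathbb R^q).
\]
Both isomorphisms are induced by maps of one-point compactifications, so they commute with the Steenrod squares. The one-point compactification of $G\times\mathbb R^q$ is a $q$-fold suspension. It follows that $\Sq^ey=0$ whenever $y\in H^*(M,Y')$ and $e>|y|-q$. By exactness, the same holds for every $y$ in the kernel of $\pi^*$.

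Take $y=zu^q$ and $e=q|u|$, so that $e>|y|-q$. The total square $\Sq(u^q)=(\Sq u)^q$ lives in degrees divisible by $q$, and $\Sq^rz=0$ for $r\ge q$. The Cartan formula therefore gives
\[
\Sq^e(zu^q)=z\Sq^e(u^q)=zu^{2q}\ne0 .
\]
So $y$ is not in the kernel of $\pi^*$.
\end{proof}

\begin{thms}\label{ex1}
There are a compactum $X$ and rank one projections $p_1,p_2,\dots$ in matrices over $\C(X)$ such that:
\begin{enumerate}
\item[(i)] for every pair in $X$ there is $q$ such that this pair, together with any $q-1$ further pairs, has partitions with empty intersection;
\item[(ii)] $\theta_1\not\precsim p_1\oplus\dots\oplus p_N$ for every $N$.
\end{enumerate}
In particular, $X$ is weakly infinite-dimensional and lacks the section property.
\end{thms}

\begin{proof}
Define powers of two by
\[
q_1=2,\qquad h_n=2^{2^n}q_n,\qquad q_{n+1}=4h_n .
\]
Then $q_i>2(h_1+\dots+h_{i-1})$. Put $X_0=\prod_{n\ge1}\mathbb{CP}^{h_n}$. Let $p_n$ be the tautological line bundle of the $n$th factor, and let $u_n\in H^2(X_0)$ be its first Chern class modulo two.

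We follow the scheme of Subsection \ref{towers}. A task is a tuple $(t,f_2,\dots,f_q)$ of members of $\mathcal F$, where $q=q_{i(t)}$. To attend to it at stage $j$, put $g=(t-c_j,f_2,\dots,f_q):X_j\to\mathbb R^q$ and
\[
X_{j+1}=\{(x,\sigma)\in X_j\times S^{q-1}\mid g(x)=\|g(x)\|\sigma\}.
\]
The projection onto $X_j$ is a trivial $q$-layer, supported on the closed set $g^{-1}(0)\subseteq\{t=c_j\}$.

(i) Given a pair $(F_1^+,F_1^-)$, choose $t\in\mathcal F$ with $t>1$ on $F_1^+$ and $t<0$ on $F_1^-$. Put $q=q_{i(t)}$. Given further pairs $(F_r^+,F_r^-)$ for $2\le r\le q$, choose $f_r\in\mathcal F$ positive on $F_r^+$ and negative on $F_r^-$. The task $(t,f_2,\dots,f_q)$ was attended to at some stage, and this provides a continuous map $\sigma:X\to S^{q-1}$ with $g=\|g\|\sigma$. The $r$th coordinate of $\sigma$ is positive on $F_r^+$ and negative on $F_r^-$. The zero sets of the coordinates are the required partitions.

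(ii) The top Chern class of $p_1\oplus\dots\oplus p_N$ reduces modulo two to $u_1\cdots u_N$. By continuity, it is enough to show that this product is nonzero in each $X_J$. Proposition \ref{reorder} factors $X_J\to X_0$ into maps $Y_{k+1}\to Y_k$, where a map with label $i$ is a trivial $q_i$-layer.

Let $\nu(n,k)$ be the number of integers in $[1,k)$ whose label is at most $n$, and put $e_{n,k}=h_n/2^{\nu(n,k)}$. Since $\nu(n,k)\le2^n-1$, the integer $e_{n,k}$ is a power of two, and is at least $2q_n$. We claim that
\[
y_k=\prod_{n\le N}u_n^{e_{n,k}}\ne0\quad\text{in }H^*(Y_k).
\]
This is clear for $k=1$. Suppose that it holds for $k$, and let $k$ have label $i$. Let $z$ be the product of those factors of $y_k$ with $n<i$, so that $|z|<q_i$. The exponents with $n\ge i$ are divisible by $2q_i$. Hence $y_k=zu^{2q_i}$ for a monomial $u$, possibly $u=1$. By Lemma \ref{steenrod}, $zu^{q_i}=y_{k+1}$ is nonzero in $H^*(Y_{k+1})$. This proves the claim.

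Taking $k=2^m$, we find that a multiple of $u_1\cdots u_N$ is nonzero in $H^*(X_J)$.
\end{proof}

Property (i) says that the transfinite covering dimension of $X$, in the sense of \cite{Bo}, is at most $\omega$. It equals $\omega$, because $X$ is infinite-dimensional by (ii).

\subsection{The section property without property C}

To obtain the section property we must allow non-trivial layers, and these can kill powers of Chern classes. We therefore replace projective spaces by skeleta of $K=K(\mathbb Z/2,2)$. We take a model of $K$ with finite skeleta $K^{(h)}$, and write $\iota$ for its fundamental class.

Apart from compacta, all spaces in this subsection have the homotopy type of CW complexes. Their fibres, pullbacks and pushouts are taken in the homotopical sense. A space is \emph{$2$-finite} if it has finitely many components and finitely many nonzero homotopy groups, all of which are finite $2$-groups. Let $\mathcal P$ be the $\infty$-category of pro-objects in $2$-finite spaces, and let $T\mapsto\widehat T$ be the completion functor. It preserves pushouts, and maps from $T$ to a $2$-finite space are the same as maps from $\widehat T$. We use three known facts; see \cite{Mo} and \cite{Lu} for the framework.

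\begin{enumerate}
\item[(P1)] Pullback along a map of $2$-finite spaces commutes with completion, and with pushouts in $\mathcal P$.
\item[(P2)] The functor $T\mapsto T^K$, formed termwise, preserves pushouts in $\mathcal P$.
\item[(P3)] For $k\ge2$, the map $\widehat{BSO(k)}\to\widehat{BSO(k)}{}^K$ is an equivalence.
\end{enumerate}

Fact (P1) is the Eilenberg--Moore theorem for $2$-finite bases. Fact (P2) holds for every connected $2$-finite space in place of $K$. This is the atomicity theorem of \cite{Lu}, which rests on the exactness of Lannes's functor $T$ (\cite{La}, \cite{Mo}). For (P3), equivalences in $\mathcal P$ are detected on homotopy limits, so we need $\Map_*(K,BSO(k)^\wedge_2)$ to be contractible. This holds because the bar construction builds $K$ from the spaces $\Sigma^r(B\mathbb Z/2)^{\wedge r}$ with $r\ge1$, while $\Map_*(B\mathbb Z/2,SO(k)^\wedge_2)$ is contractible by Miller's theorem (\cite{Mi}).

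Let $R\to B$ be a fibration of $2$-finite spaces, and let $k\ge3$. Let $M_k(R)$ be the space of triples $(\beta,e,\phi)$, where $\beta\in B$, $e\in BSO(k)$, and $\phi$ maps the fibre $S_e\cong S^{k-1}$ of the universal sphere bundle into $R_\beta$. Let $S_k(R)$ be the space of such triples together with a point of $S_e$. Define $R^{[k]}$ to be the pushout, over $B$, of the projection and the evaluation
\[
M_k(R)\longleftarrow S_k(R)\longrightarrow R .
\]
For $R'$ a $2$-finite space over $B$, write $R\to_kR'$ if there is a map $R^{[k]}\to R'$ over $B$. For all large $k$ we have $R\to_kR$. Indeed, once the fibres of $R$ have no homotopy in degrees $\ge k-1$, the space of maps $\phi$ is equivalent to its subspace of constant maps.

\begin{lms}\label{descend}
Let $\pi:Y'\to Y$ be a $k$-layer, let $Y\to B$ be a map, and suppose that $R\to_kR'\to_{k+1}R''$. If $Y'\to B$ lifts to $R$, then $Y\to B$ lifts to $R''$.
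\end{lms}

\begin{proof}
Let $E$ be an oriented bundle of rank $k$ over a compactum $C$ which maps to $B$, and let $S(E)\to Y'$ be a map over $B$. A lift of $Y'$ to $R$ gives a lift of $S(E)$, and hence a map $C\to M_k(R)$. So the double mapping cylinder $Y'\cup_{S(E)}D(E)$ lifts to $R^{[k]}$, and thus to $R'$.

We also use two standard facts about maps from compacta into CW complexes. A lift on an inverse limit comes, up to homotopy, from a finite stage. And if a map from a closed subset is a homotopy equivalence, then forming the pushout along it does not change the space of lifts. The latter follows from the homotopy extension theorem.

Let $\pi$ be supported on $G$. Then $Y'$ is the inverse limit, as $\delta\to0$, of the spaces obtained by collapsing each fibre of $\pi$ over the closed $\delta$-neighbourhood of $\overline G\setminus G$. We may replace $Y'$ by one of these spaces. There are then compact sets $F\subseteq C\subseteq Y$ and a bundle $E$ over $C$ such that $\pi$ is one-to-one outside $C$, and $\pi^{-1}(C)$ is $S(E)$ with each fibre over $F$ collapsed.

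The space $W=Y'\cup_{S(E)}D(E)$ lifts to $R'$. Its part over $F$ is $S(E\oplus\mathbb R)|_F$. Attaching $D(E\oplus\mathbb R)|_F$ gives a space $W'$ which lifts to $R''$. Collapse the discs of $W'$ over $F$, and then the remaining discs over $C$. Each step is a pushout along a homotopy equivalence, and the result is $Y$.
\end{proof}

For $R$ over $B\times K$, let $\Gamma R$ be the space over $B$ whose fibre at $\beta$ is the space of sections of $R$ over $\{\beta\}\times K$. It is the pullback of $R^K$ along $B\to(B\times K)^K$. The functor $\Gamma$ preserves $2$-finiteness and pullbacks, and it extends termwise to $\mathcal P$. There it preserves pushouts, by (P1) and (P2).

\begin{lms}\label{key}
Let $R$ be $2$-finite over $B\times K$, and let $Q,Q'$ be $2$-finite over $B$. Suppose that $\Gamma R$ maps to $Q$ over $B$, and that $Q\to_kQ'$. Then there is a $2$-finite $R'$ over $B\times K$ such that $R\to_kR'$ and $\Gamma R'$ maps to $Q'$ over $B$.
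\end{lms}

\begin{proof}
We claim that the natural map $\widehat{(\Gamma R)^{[k]}}\to\Gamma\widehat{R^{[k]}}$ is an equivalence. Since $\Gamma$ preserves pushouts, it suffices to prove the corresponding statements for $M_k$ and $S_k$.

The map $M_k(R)\to BSO(k)$ is a family of $2$-finite spaces over $B\times K$, and its base is simply connected. It is therefore pulled back from a family $M\to T$ with $T$ and $M$ $2$-finite. (Take for $T$ the universal cover of the classifying space for self-equivalences of a fibre over $B\times K$.) By (P1), $\widehat{M_k(R)}=\widehat{BSO(k)}\times_TM$. Hence, by (P3),
\[
\Gamma\widehat{M_k(R)}=\widehat{BSO(k)}{}^K\times_{T^K}\Gamma M=\widehat{BSO(k)}\times_{T^K}\Gamma M .
\]
By (P1) again, this is the completion of $BSO(k)\times_{T^K}\Gamma M=M_k(\Gamma R)$. The same argument applies to $S_k(R)$, which fibres over $BSO(k-1)$. This proves the claim.

The maps $(\Gamma R)^{[k]}\to Q^{[k]}\to Q'$ now give a map $\Gamma\widehat{R^{[k]}}\to Q'$ over $B$. It factors through $\Gamma R'$ for some term $R'$ of the pro-object $\widehat{R^{[k]}}$.
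\end{proof}

For $q\ge1$, write $R\Rightarrow_qR'$ if, for every sufficiently large $r$, there is a chain of relations $\to_k$ from $R$ to $R'$ whose successive indices are
\[
2r+1,\ 2r+2,\quad 2r-1,\ 2r,\quad\dots,\quad 2q+1,\ 2q+2 .
\]
Since $R\to_kR$ for large $k$, a chain for one large $r$ can be lengthened at its beginning to serve for all larger $r$. It follows that $R\Rightarrow_qR$ for all large $q$, and that Lemma \ref{key} remains true with $\Rightarrow_q$ in place of $\to_k$.

\begin{thms}\label{ex2}
There is a compactum which has the section property and is not a C-space.
\end{thms}

\begin{proof}
\emph{Step 1: the parameters.} Let $w_i$ be the word formed by the labels of $2^i-1,\dots,2,1$ when $m=i$. Thus $w_0$ is empty, and $w_i$ arises from $w_{i-1}$ by inserting the letter $i$ in each of its $2^{i-1}$ gaps, the ends included. Let $B_i$ be the product of $i$ copies of $K$, with fundamental classes $\iota_1,\dots,\iota_i$. Let $P_i\to B_i$ be the fibre of
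\[
\iota_1\cdots\iota_i:B_i\to K(\mathbb Z/2,2i),
\]
so that $P_0=\emptyset$. The class $\iota_1\cdots\iota_{i-1}\times\iota$ vanishes on $\Gamma P_i\times K$. By the K\"unneth formula, $\Gamma P_i$ maps to $P_{i-1}$ over $B_{i-1}$.

We construct inductively integers $q_i$, and a chain of $2$-finite spaces over $B_i$ from $P_i$ to a space $Q_i$. This chain has one relation $\Rightarrow_{q_l}$ for each letter $l$ of $w_i$, in order. The chain for $i=0$ consists of $P_0=Q_0=\emptyset$.

Given the earlier chains, choose $q_i$ so large that $R\Rightarrow_{q_i}R$ for every space $R$ occurring in them. Insert these relations in the gaps of the chain for $i-1$. Now apply Lemma \ref{key} repeatedly, starting from $P_i$. This produces the chain for $i$, together with a map $\Gamma Q_i\to Q_{i-1}$ over $B_{i-1}$.

Choose $h_i\ge2$ so large that $\Gamma Q_i$ is unchanged, up to equivalence, if sections are taken over $K^{(h_i)}$ instead of $K$. A lift of $\prod_{n\le N}K^{(h_n)}\to B_N$ to $Q_N$ would give a lift of $\prod_{n<N}K^{(h_n)}$ to $\Gamma Q_N$, and so to $Q_{N-1}$. Continuing, we would obtain a point of $Q_0=\emptyset$. Hence
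\[
X_0=\prod_{n\ge1}K^{(h_n)}
\]
does not lift to $Q_N$ for any $N$.

\emph{Step 2: the construction.} We follow the scheme of Subsection \ref{towers}, also fixing at each stage a countable dense set of positive matrices over $\C(X_j)$. A task is a pair $(t,b)$, where $b$ belongs to one of these sets and $P(x)=\chi_{[1,\infty)}(b(x))$ has rank at least $q_{i(t)}$ everywhere. To attend to it at stage $j$, let $X_{j+1}$ be the compact set of triples $(x,\sigma,\xi)$ with $x\in X_j$, $\sigma\in\mathbb R$ and $\xi\in\operatorname{ran}P(x)$, such that
\[
\sigma^2+\|\xi\|^2=1,\qquad t(x)-c_j=|t(x)-c_j|\,\sigma .
\]
The projection onto $X_j$ is supported on $\{t=c_j\}$. Over this set, its fibres are the unit spheres of $\mathbb R\oplus\operatorname{ran}P(x)$.

\emph{Step 3: $X$ has the section property.} We first show that for every pair $(F^+,F^-)$ there is $q$ with this property: each $b\in\C(X,\K)_+$ of rank at least $q$ everywhere has a section which does not vanish on some partition for the pair.

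Choose $t\in\mathcal F$ with $t>1$ on $F^+$ and $t<0$ on $F^-$, and put $q=q_{i(t)}$. Rescale $b$ so that it has at least $q$ eigenvalues $\ge2$ at each point. There is a task $(t,b')$ with $\|b-b'\|<1$, and it provides functions $\sigma$ and $\xi$ on $X$. The set $\sigma^{-1}(0)$ is a partition. On it, $\|\xi\|=1$ and $\langle b'\xi,\xi\rangle\ge1$, so the section $b\xi$ does not vanish.

Suppose now that a sequence $(b_n)$ violates the section property. By Zorn's lemma and compactness, there is a minimal closed set $Y$ in which every choice of sections of the $b_n$ has a common zero. It has at least two points. Choose a pair $(F^+,F^-)$ of subsets of $Y$ with nonempty relative interiors. By minimality there are $N$, sections $(\xi_n)_{n\le N}$ with no common zero in $Y\setminus F^-$, and sections $(\xi'_n)_{n\le N}$ with no common zero in $Y\setminus F^+$.

For a suitable $q$, the element $b_{N+1}\oplus\dots\oplus b_{N+q}$ has a section which does not vanish on some partition $L$. Write $X\setminus L=U\sqcup V$ with $U\supseteq F^+$ and $V\supseteq F^-$. The sections $\rho_U\xi_n+\rho_V\xi'_n$, for $n\le N$, have no common zero in $Y\setminus L$. This is a contradiction.

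\emph{Step 4: $X$ is not a C-space.} Suppose that it is. Apply property C to covers $\mathcal U_n$ by open sets on whose closures $\iota_n$ vanishes, pass to a finite subcover, and shrink it. This gives a closed cover $F_1,\dots,F_N$ of $X$ with $\iota_n|_{F_n}=0$. Hence $\iota_1\cdots\iota_N$ vanishes on $X$, and so on some $X_J$. In other words, $X_J$ lifts to $P_N$.

Factor $X_J\to X_0$ by Proposition \ref{reorder}, with $m\ge N$. Consider a factor $Y_{k+1}\to Y_k$ with label $i$, supported on $G$. Its fibres over $G$ are the unit spheres of $\mathbb R\oplus\operatorname{ran}P$. Here $\rank P$ is bounded, upper semicontinuous and at least $q_i$, and $P$ is continuous on each set where its rank is constant. Collapse first the fibres of largest rank, then those of the next rank, and so on. At each stage the fibres collapsed so far are those over the closed set $(\overline G\setminus G)\cup\{\rank P\ge r\}$, so the quotients are compacta. This writes $Y_{k+1}\to Y_k$ as a composite of $(2r+1)$-layers, with $r$ decreasing to $q_i$. By Lemma \ref{descend}, if $Y_{k+1}$ lifts to $R$ and $R\Rightarrow_{q_i}R'$, then $Y_k$ lifts to $R'$.

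The labels which are at most $N$ spell the word $w_N$. For a label $i>N$, we have $R\Rightarrow_{q_i}R$ for every $R$ in the chain for $N$. Descending along that chain, we find that $X_0$ lifts to $Q_N$. This contradicts Step 1.
\end{proof}

\subsection{The main theorem}

\begin{thms}\label{main}
A compactum has rank stability if and only if it has the section property. In that case, whenever $a,b\in A_+$ satisfy \textup{(\ref{gap})}, there is $v\in A$ with $v^*v=a$ and $vv^*\in\overline{bAb}$. Moreover:
\begin{enumerate}
\item[(i)] every compact metrisable C-space has rank stability;
\item[(ii)] every compactum with rank stability is weakly infinite-dimensional;
\item[(iii)] the converses of \textup{(i)} and \textup{(ii)} are both false.
\end{enumerate}
\end{thms}

\begin{proof}
Suppose that $X$ has the section property and that (\ref{gap}) holds. The function $x\mapsto\dim_xX$ is upper semicontinuous. For finite $d$, the set where it equals $d$ is therefore a countable union of compact sets. Each of these has dimension at most $d$, by the sum theorem. The set where it is infinite is closed, and $b$ has infinite rank there. This set has the section property by Lemma \ref{section} (ii). So Theorem \ref{generic} provides $v$, and $a\precsim b$.

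Conversely, suppose that $X$ has rank stability, and let the $b_n$ be nowhere zero. Then $b=\bigoplus_nb_n$ has infinite rank everywhere, so $\theta_1\precsim b$. The components of a nowhere vanishing section of $b$ have no common zero.

Now (i) is Lemma \ref{section} (i), statement (ii) follows from Proposition \ref{bounded}, and (iii) is given by Theorems \ref{ex2} and \ref{ex1}.
\end{proof}

We do not know a description of the section property in terms of open covers or partitions alone.

\section{Applications}\label{apps}

\subsection{Elements of finite rank}

For matrices over $\C(X)$, no hypothesis on $X$ as a whole is needed. It is enough to bound the dimension of the sets where the gap in rank is small.

\begin{cors}
Let $X$ be any compactum, and let $a,b\in\mathrm M_n(\C(X))_+$ satisfy $\rank a\le\rank b$. Suppose that
\[
\dim\{x\mid a(x)\ne0,\ \rank b(x)-\rank a(x)=k\}\le2k+1,\quad\forall k\ge0 .
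\]
Then $H_a$ embeds in $H_b$, and $a\precsim b$.
\end{cors}

\begin{proof}
Each displayed set is a finite union of locally closed sets, and so a countable union of compact sets. Apply Theorem \ref{generic}.
\end{proof}

The bound $2k+1$ is optimal. Over $(S^2)^{k+1}$, the sum of the $k+1$ Hopf bundles has nonzero Euler class, and so does not dominate $\theta_1$.

\subsection{Continuous fields and $\omega$-comparison}

A Cuntz semigroup has \emph{$\omega$-comparison} (\cite{OPR}) if $x\le\sum_ny_n$ whenever, for each $n$, there is $k_n$ with $(k_n+1)x\le k_ny_n$.

\begin{cors}\label{equiv}
The following are equivalent for a compactum $X$, and they hold if $X$ is a C-space:
\begin{enumerate}
\item[(i)] $X$ has rank stability;
\item[(ii)] every countably generated Hilbert $\C(X)$-module whose fibres are all infinite-dimensional is isomorphic to $\C(X,\ell^2)$;
\item[(iii)] $\mathrm{Cu}(\C(X))$ has $\omega$-comparison.
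\end{enumerate}
\end{cors}

\begin{proof}
By Theorem \ref{main}, we may replace (i) by the section property. Assume it. Let $a$ and $b$ have infinite rank everywhere. Theorem \ref{generic}, applied to $(a,b)$ and to $(b,a)$, gives $w\in\overline{bAa}$ with $\overline{Aw}=\overline{Aa}$ and $\overline{wA}=\overline{bA}$. Its polar decomposition yields $H_a\cong H_b$. Taking $a$ constant proves (ii). In the situation of (iii), $\sum_ny_n$ has infinite rank wherever $x$ is nonzero, and Theorem \ref{generic} applies again.

For the converses, let the $b_n$ be nowhere zero. If (ii) holds, then $\bigoplus_nb_n$ has a nowhere vanishing section. Suppose instead that (iii) holds. Embed $X$ in the Hilbert cube. Approximating and cutting down, we see that $b_{2n-1}\oplus b_{2n}$ dominates the pullback of an element of rank at least two over a finite-dimensional coordinate projection of $X$. By Theorem \ref{known}, $k$ copies of this element dominate $k+1$ copies of $\theta_1$ for large $k$. Hence $\theta_1\precsim\bigoplus_nb_n$.
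\end{proof}

\subsection{Corona factorisation and property C}

A $\sigma$-unital $C^*$-algebra $D$ has the \emph{corona factorisation property} if every full projection in the multiplier algebra of $D\otimes\K$ is properly infinite. Ortega, Perera and R{\o}rdam characterised this property in terms of the Cuntz semigroup (\cite{OPR}). For unital $D$, their criterion reads as follows: whenever $m\in\mathbb N$ and $\langle1\rangle\le my_n$ for all $n$, one has $\langle1\rangle\le y_1+\dots+y_N$ for some $N$.

\begin{cors}
Let $X$ be a compactum. Then $\C(X)$ has the corona factorisation property if and only if $X$ is weakly infinite-dimensional. In particular, there is a separable, unital and commutative $C^*$-algebra which has the corona factorisation property and does not have $\omega$-comparison.
\end{cors}

\begin{proof}
The criterion above is condition (ii) of Proposition \ref{bounded}. For the second statement, apply Corollary \ref{equiv} to the space of Theorem \ref{ex1}.
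\end{proof}

\begin{cors}
There is a weakly infinite-dimensional compactum, of transfinite covering dimension $\omega$, which is not a C-space.
\end{cors}

\begin{proof}
Combine Theorem \ref{ex1} with Lemma \ref{section} (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} D. F. Addis and J. H. Gresham, \emph{A class of infinite-dimensional spaces. I}, Fund. Math. 101 (1978), 195--205.

\bibitem{Bo} P. Borst, \emph{Classification of weakly infinite-dimensional spaces. I}, Fund. Math. 130 (1988), 1--25.

\bibitem{BP} J. Bosa and H. Petzka, \emph{Comparison properties of the Cuntz semigroup and applications to $C^*$-algebras}, Canad. J. Math. 70 (2018), 26--52.

\bibitem{DD} J. Dixmier and A. Douady, \emph{Champs continus d'espaces hilbertiens et de $C^*$-alg\`ebres}, Bull. Soc. Math. France 91 (1963), 227--284.

\bibitem{Dr} A. N. Dranishnikov, \emph{On a problem of P. S. Aleksandrov}, Mat. Sb. 135 (1988), 551--557.

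\bibitem{DW} J. Dydak and J. J. Walsh, \emph{Infinite-dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture}, Topology 32 (1993), 93--104.

\bibitem{EN} G. A. Elliott and Z. Niu, \emph{On the radius of comparison of a commutative $C^*$-algebra}, Canad. Math. Bull. 56 (2013), 737--744.

\bibitem{E} R. Engelking, \emph{Theory of Dimensions, Finite and Infinite}, Heldermann, 1995.

\bibitem{Fe} V. V. Fedorchuk, \emph{Weakly infinite-dimensional spaces}, Russian Math. Surveys 62 (2007), 323--374.

\bibitem{GV} V. Gutev and V. Valov, \emph{Continuous selections and $C$-spaces}, Proc. Amer. Math. Soc. 130 (2002), 233--242.

\bibitem{Ha} W. E. Haver, \emph{A covering property for metric spaces}, Lecture Notes in Math. 375, Springer, 1974, 108--113.

\bibitem{La} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992), 135--244.

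\bibitem{Lu} J. Lurie, \emph{Topics in Algebraic Topology: The Sullivan Conjecture}, MIT OpenCourseWare 18.917, 2007; lectures on $p$-profinite spaces and on the atomicity of connected $p$-finite spaces.

\bibitem{Mi} H. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984), 39--87.

\bibitem{Mo} F. Morel, \emph{Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math. France 124 (1996), 347--373.

\bibitem{OPR} E. Ortega, F. Perera and M. R{\o}rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a $C^*$-algebra}, Int. Math. Res. Not. (2012), 34--66.

\bibitem{Ph} N. C. Phillips, \emph{The radius of comparison of $C(X)$}, arXiv:2309.08786.

\bibitem{RT} L. Robert and A. Tikuisis, \emph{Hilbert $C^*$-modules over a commutative $C^*$-algebra}, Proc. Lond. Math. Soc. 102 (2011), 229--256.

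\bibitem{RSW} L. R. Rubin, R. M.ochori and J. J. Walsh, \emph{New dimension-theory techniques for constructing infinite-dimensional examples}, General Topology Appl. 10 (1979), 93--102.

\bibitem{SE} N. E. Steenrod and D. B. A. Epstein, \emph{Cohomology Operations}, Princeton University Press, 1962.

\bibitem{To1} A. S. Toms, \emph{Stability in the Cuntz semigroup of a commutative $C^*$-algebra}, Proc. Lond. Math. Soc. 96 (2008), 1--25.\bibitem{To2} A. S. Toms, \emph{Comparison theory and smooth minimal $C^*$-dynamics}, Comm. Math. Phys. 289 (2009), 401--433.

\bibitem{Us} V. V. Uspenskij, \emph{A selection theorem for $C$-spaces}, Topology Appl. 85 (1998), 351--374.

\bibitem{Vi} J. Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. 154 (1998), 110--116.

\end{thebibliography}

\end{document}
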